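\documentclass{amsart}

\usepackage{amsmath, amsthm, amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{defin}{Definition}[section]
\newtheorem{theorem}[defin]{Theorem}
\newtheorem{lemma}[defin]{Lemma}
\newtheorem{corollary}[defin]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\hh}{\hat{h}}

\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}

\begin{document}

\title[Small points, Lehmer's problem and spherical codes]{Counting points of small height: Lehmer's problem in higher rank and spherical codes}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We study how many points of height at most $\eta$ a number field of degree $n$ can contain, on the multiplicative group and on elliptic curves.

A bound of Loher and Masser from 2004 gives $O(n \log n \, e^{2n\eta})$ algebraic numbers. Using the linear programming bound for spherical codes, we replace the exponent by $O(n\eta^2 \log(1/\eta))$ for small $\eta$. We prove the same for elliptic curves. There the count stays polynomial in $n$ for heights up to order $n^{-1/2}$, whereas Masser's counting theorem from 1989 stops at order $n^{-1}$.

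It follows that on every elliptic curve, with or without complex multiplication, the points over a number field which violate Lehmer's inequality generate a group of rank at most six. For curves without complex multiplication we also obtain the lower bound $n^{-1/2-\varepsilon}$ for non-torsion points in Galois extensions. Finally, we bound the determinant of every lattice of $r \geq 3$ units from below by $(c/\log(en/r))^{r/2}$.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}

\tableofcontents

\section{Introduction}

Let $K$ be a number field of degree $n$ and let $h$ be the absolute logarithmic Weil height. For $\eta > 0$ the number of \textit{small points} of $K$ is
\[
N(K,\eta) = |\{x \in K^* : h(x) \leq \eta\}|.
\]
Similarly, let $E$ be an elliptic curve over $K$ with invariant $j_E$, and let $\hh$ be the N\'eron-Tate height attached to the divisor $(O)$. We set
\[
N(E,K,\eta) = |\{P \in E(K) : \hh(P) \leq \eta\}|.
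\]
Both numbers are finite by Northcott's theorem. How large can they be if all we know about $K$ is its degree? Every answer yields lower bounds for heights, because a few very small points have many small linear combinations.

\subsection{Uniform counting of algebraic numbers}

For a fixed field, $N(K,\eta)$ grows like a constant times $e^{2n\eta}$ when $\eta$ tends to infinity; this is Schanuel's theorem \cite{Schanuel}. Improving on a uniform estimate of Evertse \cite{Evertse}, Loher and Masser \cite{Loher-Masser} proved
\begin{equation}
\label{eq:Loher-Masser}
N(K,\eta) = O(n \log n \; e^{2n\eta})
\end{equation}
for all $n \geq 2$ and all $\eta > 0$, with an absolute implied constant.

For very small $\eta$ there is further information. Amoroso and David \cite{Amoroso-David} showed that multiplicatively independent numbers $x_1, \ldots, x_r \in K^*$ satisfy
\begin{equation}
\label{eq:Amoroso-David}
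h(x_1) \cdots h(x_r) \geq c(r) \, n^{-1} (\log 3n)^{-\kappa(r)}
\end{equation}
with positive constants $c(r)$ and $\kappa(r)$; see Amoroso and Viada \cite{Amoroso-Viada} for an explicit version. So the numbers of height at most $n^{-\varepsilon}$ generate a group of bounded rank. When $\eta$ is a small constant and $n$ tends to infinity, \eqref{eq:Amoroso-David} says nothing, and all bounds known to us have an exponent which is linear in $\eta$.

\subsection{Uniform counting on elliptic curves}

Now fix an elliptic curve $E$ over a number field $F$ and let $K$ run through the finite extensions of $F$. The elliptic \textit{Lehmer conjecture} predicts that there is a constant $c > 0$ for which \textit{Lehmer's inequality}
\begin{equation}
\label{eq:Lehmer}
\hh(P) \geq c/n
\end{equation}
holds for all non-torsion points $P \in E(K)$. Laurent \cite{Laurent} proved it up to logarithmic factors when $E$ has complex multiplication. Hindry and Silverman \cite{Hindry-Silverman} and David \cite{David} obtained weaker bounds when $j_E$ is not integral. For arbitrary curves the basic tool is the counting theorem of Masser \cite{Masser}: For a suitable $c > 0$,
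\begin{equation}
\label{eq:Masser}
N(E,K,c/n) = O(n \log 2n).
\end{equation}

\subsection{Independent points}

David and Hindry \cite{David-Hindry} studied the analogue of \eqref{eq:Amoroso-David}. It is conjectured that $\hh(P_1) \cdots \hh(P_r) \geq c/n$ holds for points $P_1, \ldots, P_r \in E(K)$ which are independent over the endomorphism ring, and they proved this up to logarithmic factors in the case of complex multiplication.

Without complex multiplication, \eqref{eq:Masser} gives the lower bound $c \, n^{-r-2} (\log 2n)^{-2}$ for this product. For the largest of the $r$ heights this amounts to the exponent $-1-2/r$, which misses \eqref{eq:Lehmer} for every $r$. Galateau and Mah\'e \cite{Galateau-Mahe} combined \eqref{eq:Masser} with Kummer theory to settle the Galois case of Lehmer's problem. For general fields, to the best of our knowledge, even the following common consequence of the two conjectures has remained open:

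\smallskip

\textit{Is there a number $r$ such that, in every field $K$, at least one out of any $r$ independent points of $E(K)$ satisfies Lehmer's inequality?}

\subsection{First observations about small points as ``almost orthogonal'' vectors}

For $z = e^{\xi + i\theta} \in \CC^*$ with $z \neq 1$ define
\[
g(z) = \log^+|z| - \log|1-z| = -\log\bigl|1 - e^{-|\xi| + i\theta}\bigr| = \sum_{l \geq 1} \frac{e^{-l|\xi|} \cos l\theta}{l}.
\]
Throughout, $\sigma$ runs over the $n$ embeddings of $K$ into $\CC$. For a place $v$ of $K$ we write $n_v$ for the local degree, and $|\cdot|_v$ extends the usual absolute value of $\Q$ below $v$. We begin with a form of Liouville's inequality.

\begin{lemma}
\label{lem:Liouville}
Every $x \in K^*$ with $x \neq 1$ satisfies $\frac{1}{n} \sum_{\sigma} g(\sigma x) \leq h(x)$.
\end{lemma}

\begin{proof}
By the product formula, $n h(x) = \sum_v n_v (\log^+|x|_v - \log|1-x|_v)$. The terms at the finite places are nonnegative by the ultrametric inequality.
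\end{proof}

Suppose for a moment that $x \neq y$ have height at most $\eta$ and that all their conjugates lie on the unit circle. Then $u(x) = n^{-1/2}(\sigma x)_\sigma$ is a unit vector in the $n$-dimensional Euclidean space $K \otimes \R$, and the lemma, applied to $x/y$, reads
\[
u(x) \cdot u(y) + \tfrac{1}{2} \, u(x^2) \cdot u(y^2) + \tfrac{1}{3} \, u(x^3) \cdot u(y^3) + \cdots \leq 2\eta.
\]
If only the first term were present, then the small points would form a spherical code with inner products at most $2\eta$. For small fixed $\eta$ and large $n$, such a code has at most $\exp(O(n\eta^2\log(1/\eta)))$ points, by the bound of Kabatiansky and Levenshtein \cite{Kabatiansky-Levenshtein}.

The other terms can be negative, so we cannot drop them for an individual pair. However, each of them is a positive semidefinite kernel in $(x,y)$. We shall see that the linear programming bound needs no more than this.

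\subsection{Summary of the main results}

Our first theorem, proved in Section~\ref{sec:main}, shows that the exponent in \eqref{eq:Loher-Masser} has the wrong order for small $\eta$.

\begin{theorem}
\label{thm:main}
Let $K$ be a number field of degree $n \geq 3$ and let $0 < \eta \leq 1/24$. Then
\[
N(K,\eta) \leq 48 \, n^{3/2} (\log n) \exp\bigl(72 \, n \eta^2 \log(1/\eta)\bigr).
\]
\end{theorem}

Bounds for spherical codes have been applied to arithmetic counting problems before: by Helfgott and Venkatesh \cite{Helfgott-Venkatesh} inside the Mordell-Weil lattice, and by Fr\k{a}czyk \cite{Fraczyk} in combination with Bilu's equidistribution theorem. In our setting the inner products themselves are never estimated. We only estimate the entries of a matrix which dominates the Gram matrix in the semidefinite order.

\smallskip

In Section~\ref{sec:elliptic} we replace $g$ by the N\'eron functions of an elliptic curve.

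\begin{theorem}
\label{thm:elliptic}
Let $E$ be an elliptic curve over a number field $K$ of degree $n \geq 3$ and let $0 < \eta \leq 1/160$. Then
\[
N(E,K,\eta) \leq 650 \, n^{3/2} (h(j_E) + \log n) \exp\bigl(6400 \, n \eta^2 \log(1/\eta)\bigr).
\]
If $\eta \leq 1/(100\sqrt{n})$, then the exponential factor can be omitted.
\end{theorem}

This answers the question above affirmatively, with $r = 7$.

\begin{theorem}
\label{thm:rank}
\begin{enumerate}
\item[(a)] Let $E$ be an elliptic curve over a number field $K$ of degree $n \geq 3$ and let $P_1, \ldots, P_r \in E(K)$ be linearly independent over $\Z$. Then
\[
\hh(P_1) \cdots \hh(P_r) \geq \frac{n^{-r/2-3}}{650^2 \, (100 r^2)^r \, (h(j_E) + \log n)^2}.
\]
\item[(b)] Let $E$ be an elliptic curve over a number field $F$. There is a constant $c > 0$ such that, for every finite extension $K$ of $F$, the points $P \in E(K)$ with $\hh(P) < c/[K:\Q]$ generate a group of rank at most $6$.
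\end{enumerate}
\end{theorem}

In Section~\ref{sec:Galois} we deduce that in Galois extensions the exponent in Lehmer's inequality can be halved, up to $\varepsilon$. For the multiplicative group the corresponding statement is due to Amoroso and Masser \cite{Amoroso-Masser}.

\begin{theorem}
\label{thm:Galois}
Let $E$ be an elliptic curve without complex multiplication over a number field $F$ and let $\varepsilon > 0$. There is a constant $c > 0$ such that, for every Galois extension $K/F$ of degree $D$, every non-torsion point $P \in E(K)$ satisfies
\[
\hh(P) \geq c \, D^{-1/2-\varepsilon}.
\]
\end{theorem}

In particular, for every fixed $\delta > 0$, Lehmer's conjecture holds for the points $P$ for which the Galois closure of $F(P)/F$ has degree at most $[F(P):F]^{2-\delta}$.

\smallskip

In Section~\ref{sec:units} we turn to units. The map $\ell(x) = (\log|\sigma x|)_\sigma$ sends the unit group of $K$ onto a lattice in a subspace of the Euclidean space $\R^n$. Bertrand \cite{Bertrand} asked whether the determinant, that is the covolume, of its sublattices of rank $r \geq 2$ is bounded from below in terms of $r$ alone. For $r \geq 3$ this follows from \eqref{eq:Amoroso-David}; see \cite{Amoroso-David-2021} for the dependence on $r$. For large $r$, \eqref{eq:Loher-Masser} gives the bound $(cr/n)^{r/2}$. We replace the ratio $n/r$ by its logarithm.

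\begin{theorem}
\label{thm:units}
There is an absolute constant $c > 0$ such that every group $\Gamma$ of units of rank $r \geq 3$ in a number field of degree $n$ satisfies
\[
\det \ell(\Gamma) \geq \left(\frac{c}{\log(en/r)}\right)^{r/2}.
\]
\end{theorem}

We have not tried to optimize the numerical constants.

\subsection{Open questions}

We do not prove Lehmer's conjecture itself, which asks for rank $0$ instead of rank $6$ in Theorem~\ref{thm:rank}. Part~(a) of that theorem improves on Masser's exponent only for $r \geq 3$, and it remains far from the conjectured bound $c/n$. We also do not know whether the factor $\log(1/\eta)$ in Theorem~\ref{thm:main} can be removed, which would give the bound $c^r$ in Theorem~\ref{thm:units}. The same factor separates the known upper and lower bounds for spherical codes with small inner products, so further arithmetic input seems to be necessary.

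\section{Small points and spherical codes: Proof of Theorem~\ref{thm:main}}
\label{sec:main}

Let $X$ be a finite set and let $u \colon X \to S^{m-1}$ be a map to the unit sphere of $\R^m$, not necessarily injective. We say that a real symmetric matrix $G$ indexed by $X$ \textit{dominates} $u$ if the matrix
\[
\bigl(G(x,y) - u(x) \cdot u(y)\bigr)_{x,y \in X}
\]
is positive semidefinite.

The proof has a geometric and an arithmetic part. In Section~\ref{sec:LP} we bound $|X|$ in terms of the entries of a dominating matrix. In Section~\ref{sec:kernel} we construct such a matrix for the small points of a number field.

\subsection{Bounding the number of points: Linear programming with a dominating matrix}
\label{sec:LP}

Let $m \geq 3$ and let $p_0 = 1, p_1, p_2, \ldots$ be the orthonormal polynomials, with positive leading coefficients, for the probability measure on $[-1,1]$ which is proportional to $(1-t^2)^{(m-3)/2}\,dt$. We call a polynomial $f = \sum_k f_k p_k$ \textit{positive definite} if all $f_k$ are nonnegative. We need the following standard facts, see Delsarte, Goethals, and Seidel \cite{DGS}.

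\begin{enumerate}
\item[(i)] We have $t p_k = a_{k+1} p_{k+1} + a_k p_{k-1}$, where $a_0 = 0$ and
\[
a_k = \sqrt{\frac{k(k+m-3)}{(2k+m-2)(2k+m-4)}} \quad \text{for } k \geq 1.
\]
\item[(ii)] The number $p_k(1)^2$ is the dimension of the space of homogeneous harmonic polynomials of degree $k$ in $m$ variables. In particular, $p_k(1)^2 \leq \binom{m+k-1}{k}$.
\item[(iii)] Products of positive definite polynomials are positive definite.
\item[(iv)] If $f$ is positive definite, then the matrix $(f(u(x) \cdot u(y)))_{x,y \in X}$ is positive semidefinite, and the sum of its entries is at least $f_0 |X|^2$.
\end{enumerate}

The test polynomials of McEliece, Rodemich, Rumsey, and Welch \cite{MRRW} and of Kabatiansky and Levenshtein \cite{Kabatiansky-Levenshtein} have the shape $(t-s)\psi(t)^2$. The factor $\psi^2$ is at the same time pointwise nonnegative and positive definite, and this is what allows us to replace the Gram matrix by a dominating matrix.

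\begin{lemma}
\label{lem:LP}
Let $k \geq 1$, $0 \leq s < a_k$, and $M \geq 1$. Suppose that $G$ dominates $u \colon X \to S^{m-1}$, that $G(x,x) \leq M$ for all $x$, and that $G(x,y) \leq s$ for all $x \neq y$. Then
\[
|X| \leq \frac{M}{a_k - s} \binom{m+k}{k}.
\]
\end{lemma}

\begin{proof}
Set $\psi = p_{k-1} + p_k$. By (i),
\[
(t - a_k)\psi = a_{k+1} p_{k+1} + a_{k-1} p_{k-2},
\]
where the last term is absent for $k = 1$. So by (iii) the polynomial
\[
f = (t-s)\psi^2 = \bigl((t-a_k)\psi\bigr) \psi + (a_k - s) \psi^2
\]
is a sum of two positive definite polynomials. The mean value of $\psi^2$ is $2$, hence $f_0 \geq 2(a_k - s)$.

Write $t_{xy} = u(x) \cdot u(y)$ and consider
\[
S = \sum_{x,y \in X} (G(x,y) - s) \, \psi(t_{xy})^2.
\]
The matrices $(G(x,y) - t_{xy})$ and $(\psi(t_{xy})^2)$ are both positive semidefinite, so their trace inner product is nonnegative. Together with (iv) this gives
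\[
S \geq \sum_{x,y \in X} f(t_{xy}) \geq 2(a_k - s)|X|^2.
\]
On the other hand, the terms of $S$ with $x \neq y$ are nonpositive. So by (ii),
\[
S \leq |X| M \psi(1)^2 \leq 2|X| M \left(\binom{m+k-2}{k-1} + \binom{m+k-1}{k}\right) \leq 2|X| M \binom{m+k}{k}.
\]
Comparing the two estimates proves the lemma.
\end{proof}

We will use the lemma in the following form.

\begin{corollary}
\label{cor:LP}
Let $m \geq 3$, $0 < \varepsilon \leq 1/4$, and $M \geq 1$. Suppose that $G$ dominates $u \colon X \to S^{m-1}$, and that
\[
G(x,x) \leq M \quad \text{and} \quad G(x,y) \leq \tfrac{1}{2} \max\{\varepsilon, m^{-1/2}\} \quad \text{for all } x \text{ and all } y \neq x.
\]
Then
\[
|X| \leq 12 \, M \, m^{3/2} \, (2/\varepsilon)^{2m\varepsilon^2}.
\]
If $m\varepsilon^2 < 1$, then the last factor can be omitted.
\end{corollary}

\begin{proof}
Take $s = \frac{1}{2}\max\{\varepsilon, m^{-1/2}\}$ and $k = \lfloor m\varepsilon^2 \rfloor + 1$, so that $s \leq \frac{1}{2}\sqrt{k/m}$. Since
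\[
(k+m-3)(m+4k) - (2k+m-2)(2k+m-4) = km + 3m - 8 > 0,
\]
we have $a_k^2 \geq k/(m+4k)$. Furthermore, $m + 4k \leq m + m/4 + 4 \leq 31m/12$. Therefore $a_k \geq 0.62\sqrt{k/m}$, and $a_k - s \geq 0.12 \, m^{-1/2}$.

Put $q = k - 1 \leq m\varepsilon^2$. Then
\[
\binom{m+k}{k} = \frac{m+k}{k} \binom{m+q}{q} \leq \frac{4m}{3} \binom{m+q}{q},
\]
and Lemma~\ref{lem:LP} gives $|X| \leq 12 M m^{3/2} \binom{m+q}{q}$. If $m\varepsilon^2 < 1$, then $q = 0$ and we are done. In general, the binomial theorem gives
\[
\binom{m+q}{q} \leq \frac{(1+\varepsilon^2)^{m+q}}{\varepsilon^{2q}} \leq e^{m\varepsilon^2} (1 + \varepsilon^{-2})^{m\varepsilon^2} \leq (2/\varepsilon)^{2m\varepsilon^2},
\]
because $e(1+\varepsilon^2) \leq 4$.
\end{proof}

\subsection{Bounding a dominating matrix: Using the product formula}
\label{sec:kernel}

The function $g$ is infinite at $z = 1$, so we have to smooth it. For $\rho > 0$ and $z = e^{\xi + i\theta} \in \CC^*$ we set
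\[
\zeta(z) = e^{-|\xi| + i\theta} \quad \text{and} \quad g_\rho(z) = -\log|1 - e^{-\rho}\zeta(z)| = \sum_{l \geq 1} \frac{e^{-l\rho}}{l} \, e^{-l|\xi|} \cos l\theta.
\]

\begin{lemma}
\label{lem:kernel}
The function $g_\rho$ has the following properties.
\begin{enumerate}
\item[(a)] $g_\rho(z) \leq g(z) + \rho/2$ for all $z \neq 1$.
\item[(b)] $g_\rho(1) \leq \log(1 + 1/\rho)$.
\item[(c)] The kernel $g_\rho(z/z') - e^{-\rho} \re \bigl(\zeta(z) \overline{\zeta(z')}\bigr)$ is positive semidefinite on $\CC^*$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $0 < b < 1$ and $|\zeta| \leq 1$ we have
\[
|1 - b\zeta|^2 - b|1-\zeta|^2 = (1-b)(1 - b|\zeta|^2) \geq 0.
\]
With $b = e^{-\rho}$ this gives (a). Part (b) follows from $1 - e^{-\rho} \geq \rho/(1+\rho)$.

For (c) write $z' = e^{\xi' + i\theta'}$. The kernels $\cos l(\theta - \theta')$ are positive semidefinite. So are the kernels $e^{-l|\xi - \xi'|}$, because $e^{-l|\xi|}$ has a positive Fourier transform. Taking the Schur complement of the kernel $e^{-|\xi - \xi'|}$ with respect to the point $0$, we see that $e^{-|\xi - \xi'|} - e^{-|\xi|}e^{-|\xi'|}$ is positive semidefinite as well. The kernel in (c) equals
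\[
e^{-\rho}\bigl(e^{-|\xi - \xi'|} - e^{-|\xi|}e^{-|\xi'|}\bigr)\cos(\theta - \theta') + \sum_{l \geq 2} \frac{e^{-l\rho}}{l} \, e^{-l|\xi - \xi'|} \cos l(\theta - \theta'),
\]
and every summand is positive semidefinite by the Schur product theorem.
\end{proof}

\subsection{Combining the two bounds, finishing the proof of Theorem~\ref{thm:main}}

Let $X$ be the set of all $x \in K^*$ with $h(x) \leq \eta$, and let $\rho = 1/(10\sqrt{n})$. For $x \in X$ consider the vector
\[
w(x) = n^{-1/2} \bigl(\zeta(\sigma x)\bigr)_\sigma.
\]
It lies in $\{(z_\sigma) \in \CC^n : z_{\bar\sigma} = \overline{z_\sigma}\}$, which is a real vector space of dimension $n$ with the inner product $\re \sum_\sigma z_\sigma \overline{z'_\sigma}$. Since
\[
\frac{1}{n} \sum_\sigma \bigl|\log|\sigma x|\bigr| \leq h(x) + h(1/x) \leq 2\eta,
\]
Jensen's inequality shows
\[
\|w(x)\|^2 = \frac{1}{n}\sum_\sigma e^{-2|\log|\sigma x||} \geq e^{-4\eta}.
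\]
We define
\[
u(x) = \frac{w(x)}{\|w(x)\|} \in S^{n-1} \quad \text{and} \quad G(x,y) = \frac{e^{\rho}}{\|w(x)\| \, \|w(y)\|} \cdot \frac{1}{n} \sum_\sigma g_\rho(\sigma x/\sigma y).
\]
By Lemma~\ref{lem:kernel}(c), summed over $\sigma$, the matrix $G$ dominates $u$.

The first factor in the definition of $G$ is positive and at most $e^{\rho + 4\eta} \leq 1.26$. Set $\varepsilon = 6\eta \leq 1/4$. For $x \neq y$ we have $h(x/y) \leq 2\eta$, so Lemma~\ref{lem:kernel}(a) and Lemma~\ref{lem:Liouville} give
\[
G(x,y) \leq 1.26 \left(2\eta + \frac{\rho}{2}\right) = 1.26 \left(\frac{\varepsilon}{3} + \frac{n^{-1/2}}{20}\right) \leq \frac{1}{2} \max\{\varepsilon, n^{-1/2}\}.
\]
By Lemma~\ref{lem:kernel}(b), and because $1 + 10\sqrt{n} \leq n^3$, we have $G(x,x) \leq 4 \log n$. Now Corollary~\ref{cor:LP} with $m = n$ yields
\[
|X| \leq 48 \, n^{3/2} (\log n) \, (3\eta)^{-72 n \eta^2},
\]
which implies the theorem. \qed

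\section{Small points of elliptic curves}
\label{sec:elliptic}

In this section we prove Theorem~\ref{thm:elliptic} and Theorem~\ref{thm:rank}. We first collect positive semidefinite kernels which bound the N\'eron functions from below. They are well known. At the archimedean places the smoothing is due to Elkies, see \cite[Chapter VI]{Lang}. At the places of bad reduction the positivity of the Fourier coefficients was used by Hindry and Silverman \cite{Hindry-Silverman}. Baker and Petsche \cite{Baker-Petsche} treat both together.

\subsection{N\'eron functions}

For $P \in E(K)$ with $P \neq O$ the height decomposes as
\begin{equation}
\label{eq:local}
n \, \hh(P) = \sum_\sigma \lambda_\sigma(\sigma P) + \sum_{v \text{ finite}} n_v \lambda_v(P),
\end{equation}
where the N\'eron functions are normalized as in \cite[Chapter VI]{Silverman}. They do not depend on the Weierstrass equation, and they do not change under extensions of the local field.

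Let $v$ be a finite place. If $|j_E|_v \leq 1$, then $E$ acquires good reduction over an extension of $K_v$, and so $\lambda_v \geq 0$ by \cite[Theorem VI.4.1]{Silverman}. Let $T$ be the set of the remaining finite places. For $v \in T$ the curve becomes a Tate curve over an extension of $K_v$. The valuation of the Tate parameter of a point defines a homomorphism $\alpha_v \colon E(K) \to \R/\Z$, and by \cite[Theorem VI.4.2]{Silverman},
\begin{equation}
\label{eq:Tate}
\lambda_v(P) \geq \beta_v(P), \quad \text{where} \quad \beta_v(P) = \tfrac{1}{2} B_2(\alpha_v(P)) \log|j_E|_v.
\end{equation}
Here
\[
B_2(t) = \frac{1}{\pi^2} \sum_{l \geq 1} \frac{\cos 2\pi l t}{l^2}
\]
is the periodic second Bernoulli polynomial. In particular, the kernel $\beta_v(P-Q)$ is positive semidefinite, and $\beta_v(O) = \frac{1}{12}\log|j_E|_v$.

At the archimedean places we use the following counterpart of Lemma~\ref{lem:kernel}, whose proof we give in Appendix~\ref{sec:appendix}.

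\begin{lemma}
\label{lem:heat}
Let $E$ be an elliptic curve over $\CC$ with N\'eron function $\lambda$, and let $0 < \rho \leq 1/50$. There are an even function $\lambda_\rho \colon E(\CC) \to \R$ and a unitary character $\chi$ of $E(\CC)$ with the following properties.
\begin{enumerate}
\item[(a)] $\lambda_\rho(z) \leq \lambda(z) + \rho/2$ for all $z \neq O$.
\item[(b)] $\lambda_\rho(O) \leq \frac{1}{12}\log^+|j_E| + \frac{1}{2}\log(1/\rho) + 3$.
\item[(c)] The kernel $\lambda_\rho(z - z') - \frac{1}{4}\re\bigl(\chi(z)\overline{\chi(z')}\bigr)$ is positive semidefinite.
\end{enumerate}
\end{lemma}

\subsection{Counting small points}

\begin{proof}[Proof of Theorem~\ref{thm:elliptic}]
Let $X$ be the set of all $P \in E(K)$ with $\hh(P) \leq \eta$, and let $\rho = 1/(30\sqrt{n}) \leq 1/50$. For every embedding $\sigma$, let $\lambda_{\sigma,\rho}$ and $\chi_\sigma$ be the functions which Lemma~\ref{lem:heat} provides for the curve $E^\sigma$. With $m = 2n$ we define the unit vectors
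\[
u(P) = n^{-1/2}\bigl(\chi_\sigma(\sigma P)\bigr)_\sigma \in \CC^n = \R^m
\]
and the matrix
\[
G(P,Q) = \frac{4}{n} \left( \sum_\sigma \lambda_{\sigma,\rho}(\sigma P - \sigma Q) + \sum_{v \in T} n_v \beta_v(P-Q) \right).
\]
It dominates $u$, by Lemma~\ref{lem:heat}(c) and because the kernels $\beta_v(P-Q)$ are positive semidefinite.

Set $\varepsilon = 40\eta \leq 1/4$. For $P \neq Q$ the parallelogram law gives $\hh(P-Q) \leq 4\eta$. So by Lemma~\ref{lem:heat}(a), \eqref{eq:local}, \eqref{eq:Tate}, and the nonnegativity of $\lambda_v$ outside $T$,
\[
G(P,Q) \leq 4\hh(P-Q) + 2\rho \leq \frac{2\varepsilon}{5} + \frac{\sqrt{2}}{15} \, m^{-1/2} \leq \frac{1}{2}\max\{\varepsilon, m^{-1/2}\}.
\]
On the diagonal the local terms $\frac{1}{12}\log^+|j_E|_v$ add up to the height of $j_E$, and Lemma~\ref{lem:heat}(b) gives
\[
G(P,P) \leq \tfrac{1}{3} h(j_E) + 2\log(30\sqrt{n}) + 12 \leq 19 \, (h(j_E) + \log n).
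\]
Since $12 \cdot 19 \cdot 2^{3/2} < 650$, Corollary~\ref{cor:LP} yields
\[
|X| \leq 650 \, n^{3/2} (h(j_E) + \log n) \, (20\eta)^{-6400 n \eta^2}.
\]
If $\eta \leq 1/(100\sqrt{n})$, then $m\varepsilon^2 = 3200 n\eta^2 < 1$, and the last factor can be omitted.
\end{proof}

\subsection{Heights of independent points}

\begin{proof}[Proof of Theorem~\ref{thm:rank}]
For (a) let $\eta = 1/(100\sqrt{n})$, which is at most $1/160$. Consider the points
\[
k_1 P_1 + \cdots + k_r P_r \quad \text{with} \quad k_i \in \Z, \quad 0 \leq k_i \leq \frac{1}{r}\sqrt{\frac{\eta}{\hh(P_i)}}.
\]
They are pairwise distinct, and they have height at most $\eta$ by the triangle inequality for $\hh^{1/2}$. An interval $[0,b]$ contains at least $b$ integers. So Theorem~\ref{thm:elliptic} gives
\[
\prod_{i=1}^r \frac{1}{r}\sqrt{\frac{\eta}{\hh(P_i)}} \leq N(E,K,\eta) \leq 650 \, n^{3/2}(h(j_E) + \log n),
\]
and (a) follows by squaring.

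For (b) let $n = [K:\Q]$. When $c$ is small enough, Northcott's theorem shows that for $n \leq 2$ all points in question are torsion points. So let $n \geq 3$. If the points with $\hh(P) < c/n$ generate a group of rank at least $7$, then seven of them are independent, and (a) gives
\[
c^7 > \frac{n^{1/2}}{650^2 \cdot 4900^7 \, (h(j_E) + \log n)^2}.
\]
The right hand side has a positive infimum over $n \geq 3$. Choosing $c^7$ below this infimum finishes the proof.
\end{proof}

\section{Points in Galois extensions}
\label{sec:Galois}

To prove Theorem~\ref{thm:Galois} we distinguish two cases, according to the rank of the group generated by the conjugates of $P$. This strategy is the one of \cite{Amoroso-David}, \cite{Galateau-Mahe}, and \cite{Amoroso-Masser}. In this section $c_1, c_2, \ldots$ are positive constants which depend only on $E$, $F$, and $\varepsilon$, and we may assume $\varepsilon \leq 1$.

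\begin{lemma}
\label{lem:torsion}
Under the assumptions of Theorem~\ref{thm:Galois}, the exponent $t$ of the torsion subgroup of $E(K)$ satisfies $t^2 \leq c_1 D^{1/2+\varepsilon}$.
\end{lemma}

\begin{proof}
By Serre's open image theorem \cite{Serre}, the absolute Galois group of $F$ acts on the torsion points of $E$ through an open subgroup of $\GL_2(\hat{\Z})$. This subgroup has finite index $d$, and it contains the principal congruence subgroup of some level $q$.

Let $R \in E(K)$ have order $t$ and complete it to a basis $R, R'$ of $E[t]$. The principal congruence subgroup is normal, so it does not depend on the choice of a basis, and it contains an element mapping $R$ to $R + qR'$. Since $K/F$ is Galois, it follows that $qR' \in E(K)$. Hence $E(K)$ contains $qE[t] = E[t']$, where $t' = t/\gcd(t,q)$. Therefore
\[
D \geq [F(E[t']):F] \geq \frac{|\GL_2(\Z/t'\Z)|}{d} = \frac{t'^3 \varphi(t')}{d} \prod_{p \mid t'} (1 - p^{-2}) \geq c_2 \, t^{4-\varepsilon}.
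\]
The claim follows because $2/(4-\varepsilon) \leq 1/2 + \varepsilon$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Galois}]
By Northcott's theorem we may assume that $n = D[F:\Q]$ is at least $3$. Fix an integer $r > 3/\varepsilon$ and let $\Gamma \subseteq E(K)$ be the group generated by the conjugates of $P$ over $F$.

Suppose first that $\Gamma$ has rank at least $r$. Then $P$ has $r$ independent conjugates, all of height $\hh(P)$. Theorem~\ref{thm:rank}(a) gives
\[
\hh(P) \geq c_3 \, n^{-1/2-3/r} (\log n)^{-2/r} \geq c_4 \, D^{-1/2-\varepsilon}.
\]

Now suppose that $\Gamma$ has rank $k < r$. The group $\Gal(K/F)$ acts on the quotient of $\Gamma$ by its torsion subgroup through a finite subgroup of $\GL_k(\Z)$. Such a subgroup injects into $\GL_k(\Z/3\Z)$, by a lemma of Minkowski. So the kernel of this action has a fixed field $F'$ with $[F':F] \leq 3^{r^2}$. For every $\tau \in \Gal(K/F')$ the difference $\tau P - P$ is a torsion point of $E(K)$. Hence $tP$ is a non-torsion point of $E(F')$, with $t$ as in Lemma~\ref{lem:torsion}. Since the degree of $F'$ is bounded, Northcott's theorem gives $\hh(tP) \geq c_5$. Thus
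\[
\hh(P) = \frac{\hh(tP)}{t^2} \geq \frac{c_5}{c_1} \, D^{-1/2-\varepsilon}. \qedhere
\]
\end{proof}

\section{Lattices of units}
\label{sec:units}

For a unit $x$ of $K$ the coordinates of $\ell(x)$ sum to zero. Together with the Cauchy-Schwarz inequality this shows
\begin{equation}
\label{eq:unit-height}
h(x) = \frac{1}{2n}\sum_\sigma \bigl|\log|\sigma x|\bigr| \leq \frac{\|\ell(x)\|}{2\sqrt{n}}.
\end{equation}
We use \eqref{eq:Amoroso-David} when the rank is small and Theorem~\ref{thm:main} when it is large.

\begin{proof}[Proof of Theorem~\ref{thm:units}]
Write $\Lambda = \ell(\Gamma)$ and $L = \log(en/r)$. We have $3 \leq r < n$ and $L \geq 1$.

Suppose first that $r \leq n^{1/4}$, and let $\mu_1 \leq \cdots \leq \mu_r$ be the successive minima of $\Lambda$. By \eqref{eq:unit-height}, and by \eqref{eq:Amoroso-David} for three numbers,
\[
\mu_1\mu_2\mu_3 \geq 8 c(3) \, n^{1/2} (\log 3n)^{-\kappa(3)} \geq (c_0 n^{1/8})^3
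\]
with an absolute constant $c_0 > 0$. Then $\mu_i \geq c_0 n^{1/8}$ for all $i \geq 3$. Minkowski's second theorem gives
\[
\det \Lambda \geq r^{-r/2} \mu_1 \cdots \mu_r \geq \bigl(c_0 n^{1/8} r^{-1/2}\bigr)^r \geq c_0^r,
\]
which suffices in this case.

Now suppose that $r > n^{1/4}$. In the span of $\Lambda$ take a cube with side length $1/(12\sqrt{L})$. By averaging, one of its translates contains at least $(12\sqrt{L})^{-r}/\det\Lambda$ points of $\Lambda$. Subtracting one of these points from all of them, we get equally many lattice vectors of length at most $\frac{1}{12}\sqrt{r/L}$. By \eqref{eq:unit-height} they come from units of height at most
\[
\eta = \frac{1}{24}\sqrt{\frac{r}{nL}} \leq \frac{1}{24}.
\]
Using $\log L \leq L - 1$ and $\log 24 \leq 4$, we find
\[
72 \, n\eta^2 \log(1/\eta) = \frac{r}{8L}\left(\log 24 + \frac{L-1}{2} + \frac{\log L}{2}\right) \leq \frac{r(L+3)}{8L} \leq \frac{r}{2}.
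\]
Furthermore, $n^{3/2}\log n \leq n^2 \leq r^8$. So Theorem~\ref{thm:main} gives
\[
\det\Lambda \geq \frac{(12\sqrt{L})^{-r}}{N(K,\eta)} \geq \frac{(144 \, e L)^{-r/2}}{48 \, r^8}.
\]
Since $(48r^8)^{1/r}$ is bounded, the theorem follows.
\end{proof}

\appendix

\section{Smoothing the archimedean N\'eron function}
\label{sec:appendix}

Here we prove Lemma~\ref{lem:heat}. Write $E(\CC) = \CC/(\Z + \Z\tau)$ with $\tau$ in the standard fundamental domain, so that $y = \im\tau \geq \sqrt{3}/2$. For $(a,b) \in \Z^2$ and real numbers $z_1, z_2$ define
\[
\chi_{a,b}(z_1 + z_2\tau) = e^{2\pi i(az_1 - bz_2)} \quad \text{and} \quad Q(a,b) = \frac{|a\tau+b|^2}{y}.
\]
The N\'eron function is continuous away from the origin, it has mean value zero, and its Fourier coefficient at $\chi_{a,b} \neq 1$ is $1/(2\pi Q(a,b))$. This is a form of Kronecker's second limit formula, see for instance \cite{Baker-Petsche}.

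For $s > 0$, Poisson summation shows that
\[
\theta_s(z) = \sum_{(a,b) \in \Z^2} e^{-\pi s Q(a,b)} \chi_{a,b}(z) = \frac{1}{s} \sum_{\omega \in \Z + \Z\tau} e^{-\pi|z-\omega|^2/(sy)}
\]
is a Gaussian lattice sum. In particular it is positive. For $z \neq O$ we have
\[
\lambda(z) = \frac{1}{2}\int_0^\infty (\theta_s(z) - 1) \, ds,
\]
because both sides are integrable, are continuous away from the origin, and have the same Fourier coefficients. We define $\chi = \chi_{0,1}$ and
\begin{equation}
\label{eq:smoothed}
\lambda_\rho(z) = \frac{1}{2}\int_\rho^\infty (\theta_s(z) - 1) \, ds = \sum_{(a,b) \neq (0,0)} \frac{e^{-\pi\rho Q(a,b)}}{2\pi Q(a,b)} \, \chi_{a,b}(z).
\end{equation}
Then (a) follows from $\theta_s > 0$.

All coefficients in \eqref{eq:smoothed} are positive. The two terms with $(a,b) = (0,\pm 1)$ add up to $\frac{y}{\pi} e^{-\pi\rho/y} \re\chi$, and for $\rho \leq 1/50$ we have
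\[
\frac{y}{\pi} \, e^{-\pi\rho/y} \geq \frac{\sqrt{3}}{2\pi} \, e^{-\pi/(25\sqrt{3})} > \frac{1}{4}.
\]
This proves (c).

It remains to bound $\lambda_\rho(O)$. The terms with $a = 0$ contribute at most $\frac{y}{\pi}\sum_{b \geq 1} b^{-2} = \pi y/6$. By \cite[Lemma 1]{BMZ} we have $e^{2\pi y} \leq |j_E| + 2079$, and hence
\[
\frac{\pi y}{6} \leq \frac{1}{12}\log^+|j_E| + 0.7.
\]
For the terms with $a \neq 0$ we write $Q(a,b) = a^2 y + (a\re\tau + b)^2/y$ and use the elementary estimates
\[
\sum_{b \in \Z} e^{-\pi s(a \re\tau + b)^2/y} \leq 1 + \sqrt{y/s} \quad \text{and} \quad \sum_{a \neq 0} e^{-\pi w a^2} \leq \min\{w^{-1/2}, w^{-2}\}.
\]
After the substitution $w = sy$, these terms contribute at most
\[
\begin{split}
\frac{1}{2}\int_{\rho y}^\infty \min\{w^{-1/2}, w^{-2}\} \left(\frac{1}{y} + w^{-1/2}\right) dw
& \leq \frac{3}{2y} + \frac{1}{2}\log^+\frac{1}{\rho y} + \frac{1}{3} \\
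& \leq \frac{1}{2}\log\frac{1}{\rho} + 2.2.
\end{split}
\]
Adding the two contributions proves (b). \qed

\end{document}
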